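\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}
\title{Chromatic homotopy theory is not algebraic when $2p<n^2+n$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem*{introone}{Theorem \ref{main 1}}
\newtheorem*{introtwo}{Theorem \ref{main 2}}
\theoremstyle{definition}
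\newtheorem{remark}[prop]{Remark}
\newtheorem{question}[prop]{Question}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
The $E(n)$-local stable homotopy category is known to have an algebraic model when $2p-2>n^2+n$. We show that, for $p\geq 5$, this range cannot be enlarged, except perhaps to include the case of equality. Whenever $2p<n^2+n$, we prove that some $E(n)_*E(n)$-comodule of finite length is not the homology of any spectrum, and that neither the $E(n)$-local nor the $K(n)$-local stable homotopy category is an algebraic triangulated category. Consequently, for $p\geq 5$, every $E(n)_*E(n)$-comodule is realizable if and only if $2p>n^2+n$. The proof approximates small subgroups of the Morava stabilizer group by abelian groups, and then obtains the comodule from a class in $K_{2p-1}(\mathbb{Z})$.
\end{abstract}
\maketitle

\section{Introduction.}

Fix a prime $p$ and a height $n\geq 1$. Height $n$ stable homotopy theory is approached through the spectral sequence
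\begin{equation}\label{adams}
\Ext^{*,*}_{E(n)_*E(n)}\left(E(n)_*,E(n)_*X\right)\Rightarrow \pi_*L_{E(n)}X,
\end{equation}
whose input is assembled from the cohomology of the Morava stabilizer groups. The subject simplifies at large primes, and two different lower bounds on $p$ are involved.
\begin{itemize}
\item When $p>n+1$, the \emph{algebra} is well behaved. The category of $E(n)_*E(n)$-comodules has finite injective dimension $n^2+n$, and Ravenel's spectral sequence relates the cohomology of the stabilizer group to that of an $n^2$-dimensional Lie algebra. Salch \cite{Salch} proved that this spectral sequence collapses for $p\gg n$. Kang--Salch \cite{KS} used the collapse to calculate the mod $p$ cohomology of the full stabilizer group for $p\gg n$, and Dotto--Le Hung \cite{DLH} made that calculation for all $p>n+1$.
\item When $p>\frac{n^2+n+2}{2}$, the \emph{topology} reduces to the algebra. This is the range in which \cite{Salch} passes from Lie algebra cohomology to homotopy groups. It is also the range in which the $E(n)$-local stable homotopy category is known to be equivalent, compatibly with homology, to the derived category of differential $E(n)_*E(n)$-comodules. That equivalence was proposed by Franke \cite{Franke}, following Bousfield's work at height $1$ \cite{Bousfield}. After an asymptotic version by Barthel--Schlank--Stapleton \cite{BSS}, it was proved by Pstr\k{a}gowski \cite{Pst} for $p>n^2+n+1$, and by Patchkoria--Pstr\k{a}gowski \cite{PP} in the stated range.
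\end{itemize}
The second bound comes from counting degrees: it makes certain obstruction groups vanish. That leaves open the possibility that the obstructions themselves vanish much sooner.

\begin{question}\label{main q}
For which $p$ and $n$ is $E(n)$-local stable homotopy theory algebraic?
\end{question}

Borrowing a phrase from \cite{Salch}, the optimistic answer would be ``whenever $p>n+1$.'' The known failures of algebraicity do not rule this out. Roitzheim's rigidity theorem \cite{Roitzheim} concerns $n=1$ and $p=2$. Nave's nonexistence theorem for Smith--Toda complexes \cite{Nave} uses an element of order $p$ in the stabilizer group of height $p-1$. Schwede's theorem \cite{Schwede} concerns the whole $p$-local stable homotopy category. To our knowledge, no nonrealizable $E(n)_*E(n)$-comodule has previously been shown to exist at a prime $p>n+1$.

We show that the optimistic answer is wrong, and that counting degrees gives the correct threshold.

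\begin{introone}
If $n^2+n>2p$, then there is an $E(n)_*E(n)$-comodule of finite length which is not isomorphic to $E(n)_*X$ for any spectrum $X$. Consequently, for $(n,p)\neq (1,2),(2,3)$, every $E(n)_*E(n)$-comodule is realizable if and only if $n^2+n<2p$.
\end{introone}

Franke's category realizes every comodule, so Theorem \ref{main 1} rules out his equivalence. For $p\geq 5$, an equivalence compatible with homology therefore exists if $p>\frac{n^2+n+2}{2}$ and does not exist if $p<\frac{n^2+n+2}{2}$ (Corollary \ref{franke cor}).

One might still hope for some other algebraic model. A triangulated category is called \emph{algebraic} if it is equivalent to the homotopy category of a pretriangulated differential graded category \cite{Keller}. Our second theorem rules out all such models, with no assumption about homology functors or smash products.

\begin{introtwo}
If $n^2+n>2p$, then neither the $E(n)$-local nor the $K(n)$-local stable homotopy category is an algebraic triangulated category.
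\end{introtwo}

The equivalence of \cite{PP} holds at the level of homotopy $k$-categories, for $k=2p-2-n^2-n$, and it respects triangulations once $k\geq 3$. So for each $p\geq 5$ there is at most one height at which it remains undecided whether the $E(n)$-local category is an algebraic triangulated category.

The proof has four steps.
\begin{itemize}
\item The first obstruction to realizing a module comes from a single class $o$ in topological Hochschild cohomology, of degree $2p$. In section \ref{review} we attach to any such class $\gamma$ a coefficient $c(\gamma)$, by restricting it to $\Zp$. For Morava $E$-theory this coefficient is a unit times $v_1$. For a differential graded ring it is zero.
\item The difficulty is to find a \emph{module} on which a given cohomology class acts nontrivially. In section \ref{poly} we do this over a polynomial ring of any even dimension $d>2p$. We start with a class in $K_{2p-1}(\mathbb{Z})$ and push it down, by localization sequences, to a $K_0$-group generated by modules of finite length equipped with a self-extension. This gives one module which detects every $\gamma$ with a suitable coefficient.
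\item The twisted group ring, over the Lubin--Tate ring, of a very small open subgroup of the stabilizer group agrees to high order with a polynomial ring of dimension $n^2+n$. In section \ref{small} we use this to transport the module.
\item In section \ref{main section} we apply the result to $o$, which gives Theorem \ref{main 1}, and to the difference between $o$ and the obstruction class of a hypothetical algebraic model, which gives Theorem \ref{main 2}.
\end{itemize}

Several ideas are borrowed. The obstruction class and its description by Toda brackets are due to Benson--Krause--Schwede \cite{BKS} and Sagave \cite{Sagave}. Hochschild classes acting on modules were used to obstruct enhancements by Rizzardo--Van den Bergh \cite{RVdB}. The use of localization sequences to produce finite length modules with unexpected properties goes back to Roberts--Srinivas \cite{RS}. The approximation in section \ref{small} is a quantitative form of the ``pro Tor-unitality'' arguments of \cite{Morrow}.

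\subsection{Conventions.}
\begin{itemize}
\item We put $q=2p-2$ and $k=\mathbb{F}_{p^n}$. All rings and spectra are $p$-local, and $S$ is the $p$-local sphere. Ring spectra are $\mathbb{E}_1$-rings.
\item Discrete rings and modules are identified with their Eilenberg--Mac Lane spectra. Modules are left modules, tensor products are derived, and an unadorned $\otimes$ of spectra is over $S$. Bimodules are bimodule \emph{spectra}; maps between them need not be $\mathbb{Z}$-linear.
\item For a ring $\Lambda$ and a bimodule $N$, we write $\THH^s(\Lambda;N)$ for the group of homotopy classes of bimodule maps $\Lambda\to\Sigma^sN$. Tensoring such a class $\gamma$ with a module $M$ gives a map $\gamma_M:M\to\Sigma^sN\otimes_\Lambda M$.
\item If $N=B$ is a quotient ring of $\Lambda$ and $M$ is a $B$-module, we compose with the action map and regard $\gamma_M$ as an element of $\Ext^s_\Lambda(M,M)$. Equivalently, $\gamma_M$ is the image of $\gamma$ under the change of coefficients $B\to\Hom_S(M,M)$.
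\end{itemize}

\section{Review of the first obstruction to realizing a module.}\label{review}

Most of this section is known in some form; see especially \cite{Sagave}. We include proofs of the precise statements that we need.

\subsection{The class $o$ and the coefficient $c$.}

\begin{definition}
A ring spectrum $L$ is \emph{sparse} if $\pi_iL=0$ unless $q$ divides $i$, and $\pi_qL$ contains a unit $v$. We then write $\Lambda=\pi_0L$, $\Omega=\pi_qL$, and $\ell=\tau_{\geq 0}L$. A $\Lambda$-module $M$ is \emph{realizable over $L$} if $\pi_*L\otimes_\Lambda M\cong\pi_*Y$ for some $L$-module $Y$.
\end{definition}

The $\ell$-module $\tau_{\geq q}\ell=\fib(\ell\to\Lambda)$ is free on $v$, on either side. Hence $\Lambda\otimes_\ell\Lambda$ has just two nonzero homotopy groups, and there is a cofiber sequence of $\Lambda$-bimodules
\begin{equation}\label{def o}
\Sigma^{q+1}\Omega\longrightarrow\Lambda\otimes_\ell\Lambda\longrightarrow\Lambda\stackrel{o}{\longrightarrow}\Sigma^{2p}\Omega.
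\end{equation}
This defines the \emph{obstruction class} $o\in\THH^{2p}(\Lambda;\Omega)$ of $L$.

\begin{lemma}\label{realizable}
If $M$ is realizable over $L$, then $o_M=0$.
\end{lemma}
\begin{proof}
Let $Y$ realize $M$. Then $\Lambda\otimes_\ell\tau_{\geq 0}Y\simeq M$. Applying $\Lambda\otimes_\ell-$ to the truncation $\tau_{\geq 0}Y\to M$ gives a section of $\Lambda\otimes_\ell M\to M$. Now tensor \eqref{def o} with $M$.
\end{proof}

By B\"okstedt's calculation \cite{Bok}, the only nonzero groups $\THH_i(\Zp)$ with $i\leq 2p$ are $\THH_0(\Zp)=\Zp$ and $\THH_{2p-1}(\Zp)\cong\mathbb{Z}/p$. Fix a generator of the latter. For a $\Zp$-module $N$, we obtain natural isomorphisms
\[\THH^{2p}(\Zp;N)\cong\pi_0\Map_{\Zp}\left(\THH(\Zp),\Sigma^{2p}N\right)\cong\Ext^1_{\Zp}(\mathbb{Z}/p,N)\cong N/pN.\]

\begin{definition}
For a discrete $\Lambda$-bimodule $N$ and $\gamma\in\THH^{2p}(\Lambda;N)$, the \emph{coefficient} $c(\gamma)\in N/pN$ is the restriction of $\gamma$ along $\Zp\to\Lambda$.
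\end{definition}

Let $v_1\in\pi_q(S/p)$ be Adams' element. We also write $v_1$ for its image in $\pi_q(L/p)=\Omega/p\Omega$.

\begin{lemma}\label{coefficient}
There is an $\epsilon\in\mathbb{F}_p^\times$ such that $c(o)=\epsilon v_1$ for every sparse $L$. In particular, $c(o)=0$ if $L$ is a differential graded ring.
\end{lemma}
\begin{proof}
Let $I=\fib(\Zp\otimes\Zp\to\Zp)$. For discrete $N$, classes in $\THH^{2p}(\Zp;N)$ correspond bijectively to bimodule maps $I\to\Sigma^{q+1}N$. The restriction of $o$ corresponds to the map $I\to\Sigma^{q+1}\Omega$ induced on fibers by $\Zp\otimes\Zp\to\Lambda\otimes_\ell\Lambda$.

Let $F=\fib(S/p\to\mathbb{Z}/p)$. Then $v_1$ lifts uniquely to $\pi_qF$, and $1\otimes v_1$ defines an element
\[\tau\in\pi_q(\Zp\otimes F)\cong\pi_{q+1}(\Zp\otimes\mathbb{Z}/p)\cong\pi_{q+1}(I/p).\]
The map $F\to\fib(\ell/p\to\Lambda/p)=(\tau_{\geq q}\ell)/p$ sends $v_1$ to $v_1$. So the map $I\to\Sigma^{q+1}\Omega$ sends $\tau$ to $v_1\in\Omega/p\Omega$.

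On the other hand, evaluation on $\tau$ is a natural map $N/pN\cong\THH^{2p}(\Zp;N)\to N/pN$, so it is multiplication by some $e\in\mathbb{F}_p$. Thus $e\,c(o)=v_1$ for every $L$. The case $L=E(1)$ shows that $e\neq 0$. Finally, the unit of a differential graded ring factors through $\Zp$, and $\pi_q(\mathbb{Z}/p)=0$.
\end{proof}

\subsection{The obstruction depends only on the triangulation.}

Write $\langle L\rangle$ for the smallest full triangulated subcategory of the homotopy category of $L$-modules which contains $L$.

\begin{lemma}\label{invariance}
Let $L$ and $L'$ be sparse, with obstruction classes $o$ and $o'$. Suppose there is a triangulated equivalence $\langle L\rangle\simeq\langle L'\rangle$ sending $L$ to $L'$, and use it to identify $\pi_*L$ with $\pi_*L'$. If $\Lambda$ is noetherian, then $o_M=o'_M$ for every finitely generated $\Lambda$-module $M$.
\end{lemma}
\begin{proof}
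Choose an exact sequence $P_q\to\dots\to P_0\to M\to 0$ with each $P_i$ finitely generated and free. Let $K_i$ be the kernel of the map out of $P_i$, and let $L[P_i]$ be the free $L$-module with $\pi_0=P_i$. Put $X_0=L[P_0]$. For $1\leq i\leq q$, let $X_i$ be a cone of the map $\Sigma^{i-1}L[P_i]\to X_{i-1}$ classified by $P_i\to K_{i-1}\subseteq\pi_{i-1}X_{i-1}$.

This makes sense by induction: for $0<i<q$, the only nonzero homotopy groups of $X_i$ in degrees $0,\dots,q-1$ are $\pi_0=M$ and $\pi_i=K_i$. At the last step we get an extension
\begin{equation}\label{extension}
0\to\Omega\otimes_\Lambda M\to\pi_qX_q\to K_q\to 0.
\end{equation}
The construction uses only the triangulated category $\langle L\rangle$. So it suffices to recover $o_M$ from \eqref{extension}.

The same construction over $\ell$ gives an $\ell$-module $X$ with $L\otimes_\ell X\simeq X_q$. It has $\pi_0X=M$ and $\pi_iX=0$ for $0<i<q$, and $\pi_qX$ is the extension \eqref{extension}. Moreover $\Lambda\otimes_\ell X$ is the complex $P_q\to\dots\to P_0$. The truncation $X\to M$ induces a map of cofiber sequences
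\[\xymatrix{
\Sigma^qK_q\ar[r]\ar[d]_e&\Lambda\otimes_\ell X\ar[r]\ar[d]&M\ar[r]\ar@{=}[d]&\Sigma^{q+1}K_q\ar[d]^{\Sigma e}\\
\Sigma^{q+1}\Omega\otimes_\Lambda M\ar[r]&\Lambda\otimes_\ell M\ar[r]&M\ar[r]^-{o_M}&\Sigma^{2p}\Omega\otimes_\Lambda M.
}\]
So $o_M$ is the Yoneda product of $e\in\Ext^1_\Lambda(K_q,\Omega\otimes_\Lambda M)$ with the class of the resolution.

The fiber of $e$ is $\Lambda\otimes_\ell\tau_{\geq q}X$, whose $\pi_q$ is $\pi_qX$. Thus $e$ classifies an extension with middle term $\pi_qX$. Its surjection to $K_q$ is induced by $X\to\Lambda\otimes_\ell X$. Its inclusion is the multiplication $\Omega\otimes_\Lambda\pi_0X\to\pi_qX$, by naturality along the map to $X$ from the free $\ell$-module on $P_0$. So this extension is \eqref{extension}.
\end{proof}

\subsection{The ring of operations in Morava $E$-theory.}\label{operations}

Let $E$ be the Morava $E$-theory of the height $n$ Honda formal group over $k$. Thus $E_*=A[u^{\pm1}]$, where $|u|=2$ and $A=W(k)[[u_1,\dots,u_{n-1}]]$. Write $\m_A$ for the maximal ideal of $A$. Let $\mathcal{O}$ be the endomorphism ring of the formal group, which is free of rank $n^2$ over $\mathbb{Z}_p$, and let $\mathbb{G}=\mathcal{O}^\times\rtimes\mathrm{Gal}(k/\mathbb{F}_p)$. The ring $\pi_*\End(E)$ is the twisted completed group ring $E_*[[\mathbb{G}]]$ \cite{Hovey}.

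The central subgroup $\mu=\mu_{p-1}\subseteq\mathbb{Z}_p^\times$ splits off a summand $\hat E=E^{h\mu}$ of $E$, with $\hat E_*=A[v^{\pm1}]$ and $v=u^{p-1}$. \emph{From now on,} we put
\[L=\End(\hat E),\qquad G=\mathbb{G}/\mu,\qquad\Lambda=A[[G]],\qquad\Omega=\hat E_q[[G]].\]
Then $\pi_*L=\hat E_*[[G]]$, so $L$ is sparse. For $n\geq 2$, we may choose the coordinates so that $v_1=u_1v$ in $\Omega/p\Omega$.

\begin{lemma}\label{comodules}
For each finite $\Lambda$-module $M$ there is an $E(n)_*E(n)$-comodule $C$ of finite length with the following property: if $C\cong E(n)_*X$ for some spectrum $X$, then $M$ is realizable over $L$.
\end{lemma}
\begin{proof}
Base change along $E(n)_*\to E_*$ is an equivalence from $E(n)_*E(n)$-comodules to $E_*E$-comodules, and it sends $E(n)_*X$ to $E_*X$ \cite{HS}. On a module killed by a power of $\m_A$, an $E_*E$-comodule structure is the same as a continuous semilinear action of $\mathbb{G}$ \cite{Hovey}. Let $C$ correspond to $E_*\otimes_AM$. If $C\cong E(n)_*X$, then taking $\mu$-invariants gives $\hat E_*X\cong\hat E_*\otimes_AM$ as $\hat E_*[[G]]$-modules. So the $L$-module $\hat E\otimes X$ realizes $M$.
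\end{proof}

\section{A detecting module over a polynomial ring.}\label{poly}

Fix an even integer $d>2p$, and put $j=d-2p$, so that $j\geq 2$ is even. Let $V$ be a finite \'etale local $\Zp$-algebra with residue field $k$, and put
\[R=V[y_1,\dots,y_{d-1}],\qquad\m=(p,y_1,\dots,y_{d-1}).\]
This section proves the following.

\begin{prop}\label{detect}
There is a finite $R$-module $M$, supported at $\m$, such that $\gamma_M\neq 0$ for every $\gamma\in\THH^{2p}(R;R)$ whose coefficient $c(\gamma)\in R/p$ lies outside the ideal $(y_1^2,\dots,y_{d-1}^2)$.
\end{prop}

\subsection{$K$-theory with coefficients in a bimodule.}

For a ring $B$ and a bimodule $N$, consider the stable $\infty$-category of pairs $(P,x)$, where $P$ is a perfect $B$-module and $x:P\to N\otimes_BP$ is a map. Let $K(B;N)$ be its connective $K$-theory. Let $\widetilde K(B;N)$ be the cofiber of the split map $K(B)\to K(B;N)$ given by $P\mapsto(P,0)$. We use four known results.
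\begin{itemize}
\item[(K1)] There is a trace $\tr:\widetilde K(B;N)\to\THH(B;N)$, natural in the pair $(B,N)$. Its composite with the map $K(B)\to\widetilde K(B;B)$ given by $P\mapsto(P,\mathrm{id})$ is the usual trace $K(B)\to\THH(B)$ \cite{DM,HNS}.
\item[(K2)] For $B$ discrete and $i\geq 1$, the category of pairs for $N=\Sigma^iB$ is naturally equivalent to the category of perfect modules over the trivial square-zero extension $B\oplus\Sigma^{i-1}B$. Here $P$ is recovered by base change to $B$ \cite{DM,Raskin}.
\item[(K3)] The trace $K_{2p-1}(\mathbb{Z})\to\THH_{2p-1}(\mathbb{Z})\cong\mathbb{Z}/p$ is surjective. This is due to B\"okstedt; see \cite{Rognes}.
\item[(K4)] For a trivial square-zero extension of $\mathbb{Q}$ by a connective module, the relative $K$-group in degree $i$ is the relative cyclic homology group in degree $i-1$ \cite{Goodwillie,DGM}.
\end{itemize}

Write $F_i(B)=\widetilde K(B;\Sigma^iB)$. For a functor $F$ from localizations of $R$ to spectra, let $\Gamma_\m F$ be the total fiber of the $d$-dimensional cube obtained by inverting the subsets of $\{p,y_1,\dots,y_{d-1}\}$. Let $\Gamma_pF(B)=\fib(F(B)\to F(B[1/p]))$. Put $R'=R[1/y_1\cdots y_{d-1}]$. The last edge of the cube gives a natural map
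\[\partial:\pi_{s+d-1}\Gamma_pF(R')\to\pi_s\Gamma_\m F.\]
For $F(B)=\Sigma^dB$ and $s=0$, this is the quotient map from $R'[1/p]/R'$ to the local cohomology group $H^d_\m(R)$.

If $P$ is a perfect $R$-module supported at $\m$, then a pair $(P,x:P\to\Sigma^iP)$ has a class $[P,x]\in\pi_0\Gamma_\m F_i$. This class is additive in cofiber sequences of pairs, and $[P,0]=0$.

\begin{lemma}\label{modules generate}
Every element of $\pi_0\Gamma_\m F_j$ has the form $\pm[M,x]$, where $M$ is a finite $R$-module supported at $\m$, placed in degree $0$.
\end{lemma}
\begin{proof}
Nonconnective $K$-theory with supports in $\m$ is the total fiber of the cube of localizations, both for $R$ and for $R\oplus\Sigma^{j-1}R$ \cite{TT}, \cite[Appendix A]{CMNN}. The negative $K$-groups of a connective ring spectrum depend only on $\pi_0$ \cite[Theorem 9.53]{BGT}. So, by (K2), $F_j$ is also the relative \emph{nonconnective} $K$-theory. It follows that $K_0$ of the category of pairs supported at $\m$ surjects onto $\pi_0\Gamma_\m F_j$. Hence every element has the form $[P,x]$.

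We now shorten $P$. Suspension changes the sign of the class, so we may suppose that the homology of $P$ lies in degrees $0,\dots,b$, with $b\geq 1$. Put $R_a=R/(p^a,y_1^a,\dots,y_{d-1}^a)$. This is a Koszul complex, so
\[\colim_a\pi_0\Map_R(R_a,Q)\cong H_0(Q)\]
for every complex $Q$ supported at $\m$.

Taking $Q=P$ gives a map $g:R_a^{\oplus r}\to P$ which is surjective on $H_0$. Taking $Q=\Sigma^jP$, which has $H_0=0$, shows that $x\circ g$ becomes null after increasing $a$. A nullhomotopy makes $g$ into a map of pairs $(R_a^{\oplus r},0)\to(P,x)$. Its cofiber has the same class as $(P,x)$, and has homology in degrees $1,\dots,b$. By induction we arrive at a complex with a single homology group. That group is finitely generated and supported at $\m$, hence finite.
\end{proof}

\begin{lemma}\label{zeta}
There is a class $\zeta\in\pi_{d-1}\Gamma_pF_j(\Zp)$ whose trace generates
\[\pi_{d-1}\Gamma_p\Sigma^j\THH(\Zp)\cong\THH_{2p-1}(\Zp)\cong\mathbb{Z}/p.\]
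\end{lemma}
\begin{proof}
The functor $\widetilde K(\Zp;-)$ sends $0$ to $0$, so there is an assembly map $\Sigma^jF_0(\Zp)\to F_j(\Zp)$. The trace carries it to the equivalence $\Sigma^j\THH(\Zp)\simeq\THH(\Zp;\Sigma^j\Zp)$. By (K1) and (K3), some class in $\pi_{d-1}F_j(\Zp)$ therefore has a generator as its trace.

Since $j$ is even, $\mathbb{Q}\oplus\Sigma^{j-1}\mathbb{Q}$ is the free graded-commutative algebra on a class $\eta$ of degree $j-1$. Its reduced cyclic homology is spanned by the forms $\eta(\mathrm{d}\eta)^{r-1}$, which have odd degrees $rj-1$. By (K2) and (K4), $F_j(\mathbb{Q})$ has no homotopy in odd degrees. As $d-1$ is odd, our class lifts to $\Gamma_pF_j(\Zp)$. The displayed isomorphism holds because $\THH(\mathbb{Q})=\mathbb{Q}$.
\end{proof}

\subsection{Construction of the module.}

\begin{proof}[Proof of Proposition \ref{detect}]
Put $f=(y_1\cdots y_{d-1})^{-2}\in R'$. The ring map $\Zp\to R'$, together with the bimodule map $\Zp\to R'$ sending $1$ to $f$, induces a map $f_*:\Gamma_pF_j(\Zp)\to\Gamma_pF_j(R')$. By Lemma \ref{modules generate}, we can write
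\[\partial(f_*\zeta)=\pm[M,x]\in\pi_0\Gamma_\m F_j\]
with $M$ a finite module. We claim that this $M$ works.

Let $\gamma\in\THH^{2p}(R;R)$. For a localization $B$ of $R$, tensoring $\gamma$ with $B$ on both sides gives a bimodule map $B\to\Sigma^{2p}B$, naturally in $B$. We obtain a natural transformation
\[\chi:F_j(B)\stackrel{\gamma}{\longrightarrow}F_d(B)\stackrel{\tr}{\longrightarrow}\Sigma^d\THH(B)\longrightarrow\Sigma^dB,\]
where the last map is the augmentation of $\THH$ of a commutative ring. It induces a homomorphism $\chi:\pi_0\Gamma_\m F_j\to H^d_\m(R)$. The first arrow sends $[M,x]$ to $[M,\Sigma^j\gamma_M\circ x]$. So if $\gamma_M=0$, then $\chi[M,x]=0$.

We now evaluate $\chi$ on $\partial(f_*\zeta)$. Since the trace is natural in the bimodule, $\chi\circ f_*$ is the trace followed by the $j$th suspension of a map $\THH(\Zp)\to\Sigma^{2p}R'$. That map corresponds to the $\Zp$-bimodule map
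\[\Zp\stackrel{f}{\longrightarrow}R'\stackrel{\gamma}{\longrightarrow}\Sigma^{2p}R'.\]
Because $\gamma$ is $R'$-linear, this has class $f\,c(\gamma)$ in $\Ext^1(\mathbb{Z}/p,R')=R'/p$.

An element $z$ of this $\Ext$ group induces, on $\pi_{2p-1}\Gamma_p$, the map $\mathbb{Z}/p\to R'[1/p]/R'$ which sends $1$ to $\pm z/p$. By Lemma \ref{zeta}, then, up to a unit of $\mathbb{F}_p$ we have
\[\chi[M,x]=\frac{c(\gamma)}{p\,y_1^2\cdots y_{d-1}^2}\in H^d_\m(R).\]
This vanishes only if $c(\gamma)\in(y_1^2,\dots,y_{d-1}^2)$.
\end{proof}

We will need a version with finite coefficients.

\begin{corollary}\label{detect finite}
There is an integer $t$ such that $\m^tM=0$, and such that $\gamma_M\neq 0$ for every $\gamma\in\THH^{2p}(R;R/\m^t)$ with $c(\gamma)\in\mathbb{F}_p^\times\cdot y_1$.
\end{corollary}
\begin{proof}
Choose $s$ with $\m^sM=0$ and $\m^s\subseteq(p,y_1^2,\dots,y_{d-1}^2)$. The homotopy groups of $\THH(R)$ are finitely generated $R$-modules, since $R$ is \'etale over a polynomial ring over $\Zp$. So there is a cochain complex $(C^\bullet,\delta)$ of finitely generated free $R$-modules such that $\THH^*(R;R/J)=H^*(C^\bullet/JC^\bullet)$ for every ideal $J$.

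By the Artin--Rees lemma, there is a $t\geq s$ with
\[\delta(C^{2p})\cap\m^tC^{2p+1}\subseteq\delta(\m^sC^{2p}).\]
Hence every $\gamma\in\THH^{2p}(R;R/\m^t)$ has the same image in $\THH^{2p}(R;R/\m^s)$ as some $\gamma'\in\THH^{2p}(R;R)$. Then $\gamma_M=\gamma'_M$, and $c(\gamma')\equiv c(\gamma)$ modulo $\m^s$. Apply Proposition \ref{detect} to $\gamma'$.
\end{proof}

\section{Small subgroups of the Morava stabilizer group.}\label{small}

Now take $d=n^2+n$, which is even, and assume that $d>2p$. In particular $n\geq 2$. Fix a $\mathbb{Z}_p$-basis $e_1,\dots,e_{n^2}$ of $\mathcal{O}$. For $r\geq 3$, put
\[U_r=1+p^r\mathcal{O}\subseteq G,\qquad g_i=1+p^re_i,\qquad\Lambda_r=A[[U_r]].\]
The ring $\Lambda_r$ is local. Write $\n$ for its maximal ideal, and rename the elements
\[u_1,\dots,u_{n-1},\ g_1-1,\dots,g_{n^2}-1\]
as $y_1,\dots,y_{d-1}$.

\begin{lemma}\label{almost commutative}
Let $a\geq 3$. For all sufficiently large $r$, the following hold.
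\begin{enumerate}
\item There is a ring isomorphism $\Lambda_r/\n^a\cong R/\m^a$ which preserves each $y_i$.
\item The $\n$-adic associated graded ring of $\Lambda_r$ is a polynomial ring over $k$ on $d$ generators of degree $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $r\geq a$, and large enough that $U_r$ acts trivially on $A/\m_A^a$. The group $U_r$ is uniform, its subgroup of $p^a$th powers is $U_{r+a}$, and $U_r/U_{r+a}\cong(\mathbb{Z}/p^a)^{n^2}$ with basis $\{g_i\}$. Since $g^{p^a}-1\in\n^a$ for all $g\in U_r$, both rings in (1) are the quotient of $(A/\m_A^a)[(\mathbb{Z}/p^a)^{n^2}]$ by the $a$th power of its maximal ideal.

For (2), commutators in $U_r$ are $p^r$th powers. So, by Lazard's theory, the associated graded of $\mathbb{Z}_p[[U_r]]$ for its maximal ideal is the commutative polynomial ring on the symbols of $p$ and the $g_i-1$ (see \cite[III.2.3]{Lazard} or \cite[Chapter 7]{DDMS}). Each $g_i$ acts trivially on $A/\m_A^3$, so $g_i(z)-z\in\m_A^{b+2}$ for all $z\in\m_A^b$. The twisting of $A[[U_r]]$ therefore disappears in the associated graded ring, which is obtained by extending scalars to $k$ and adjoining the symbols of $u_1,\dots,u_{n-1}$.
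\end{proof}

It follows from (2) that $\Lambda_r$ is noetherian. So is $\Lambda$, which is a finitely generated $\Lambda_r$-module.

The next proposition says that $\Lambda_r$ resembles $R$ homologically as well. The point is that the required order of approximation is independent of $r$.

\begin{prop}\label{transfer}
Fix $t\geq 1$, and put $B=R/\m^t$. For all sufficiently large $r$, we have $B\cong\Lambda_r/\n^t$, and there is a homomorphism
\[\sigma^*:\THH^*(\Lambda_r;N)\to\THH^*(R;N),\]
natural in the $B$-bimodule spectrum $N$. For $N=B$ and $\gamma$ of degree $2p$, it satisfies $c(\sigma^*\gamma)=c(\gamma)$.
\end{prop}
\begin{proof}
Put $t'=(d+1)t$, and apply Lemma \ref{almost commutative} with $a=t'$. Write $B_b=\Lambda_r/\n^b$. For $b\leq t'$, this is also a quotient of $R$.

By completeness, the Koszul resolution over the associated graded ring lifts to a strict filtered free resolution $P_\bullet$ of $k$ over $\Lambda_r$, of length $d$. Strictness means that a boundary lying in $\n^{b+1}P_{i-1}$ is the boundary of an element of $\n^bP_i$. We claim that
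\[\Tor_i^{\Lambda_r}(B_{b+1},k)\to\Tor_i^{\Lambda_r}(B_b,k)\]
is zero for $i\geq 1$. Indeed, a class in the source is represented by some $z\in P_i$ whose boundary lies in $\n^{b+1}P_{i-1}$. After changing $z$ by an element of $\n^bP_i$, it is a cycle in $P_\bullet$, and so a boundary.

The module $B$ has a filtration with $t$ quotients, each a sum of copies of $k$. It follows that $\Tor_i^{\Lambda_r}(B_{b+t},B)\to\Tor_i^{\Lambda_r}(B_b,B)$ is zero for $i\geq 1$, and that these groups vanish for $i>d$.

For $t\leq b\leq t'$, put
\[T_b=B_b\otimes_{\Lambda_r}B,\qquad T_b^+=\tau_{\geq 1}T_b.\]
We regard these as objects of the derived category of $R\otimes_{\mathbb{Z}}R$. We have $H_0(T_b)=B$. The homology of $T_b^+$ lies in degrees $1,\dots,d$, and each map $T^+_{b+t}\to T^+_b$ is zero on homology.

A map which is zero on homology carries $\tau_{\geq i}$ of its source into $\tau_{\geq i+1}$ of its target. So the $d$-fold composite $T^+_{t'}\to T^+_t$ is null. Therefore $T_{t'}\to T_t$ factors through $B$. Precomposing with $R\to B$, we get a $\mathbb{Z}$-linear map of $R$-bimodules
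\[\sigma:R\to B\otimes_{\Lambda_r}B\]
which sends $1$ to $1\otimes 1$ on $H_0$.

An element of $\THH^s(\Lambda_r;N)$ is the same as a map of $B$-bimodules $B\otimes_{\Lambda_r}B\to\Sigma^sN$. Define $\sigma^*$ to be precomposition with $\sigma$.

The classes $c(\gamma)$ and $c(\sigma^*\gamma)$ are the restrictions of $\gamma$ along two maps $\Zp\to B\otimes_{\Lambda_r}B$. Both are maps in the derived category of $\Zp$, and both send $1$ to $1\otimes 1$. So they are homotopic, and $c(\sigma^*\gamma)=c(\gamma)$.
\end{proof}

\begin{theorem}\label{detection}
Suppose that $n^2+n>2p$. There is a finite $\Lambda$-module $\widetilde M$ such that $\gamma_{\widetilde M}\neq 0$ for every $\gamma\in\THH^{2p}(\Lambda;\Omega)$ with $c(\gamma)\in\mathbb{F}_p^\times\cdot v_1$.
\end{theorem}
\begin{proof}
Take $M$ and $t$ from Corollary \ref{detect finite}, and put $B=R/\m^t$. Choose $r$ large enough for Proposition \ref{transfer}, and large enough that $U_r$ fixes $v$ modulo $\m_A^t$. Then $M$ is a $\Lambda_r$-module through $B$. Put
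\[\widetilde M=\Lambda\otimes_{\Lambda_r}M.\]
This is a finite module, since $\Lambda$ is free of finite rank over $\Lambda_r$.

As a $\Lambda_r$-bimodule, $\Omega=\hat E_q[[G]]$ is a direct sum indexed by the double cosets of $U_r$ in $G$. Project onto the summand $v\Lambda_r$, and then send $v\lambda$ to the class of $\lambda$ in $B$. By the choice of $r$, this defines a $\Lambda_r$-bimodule map $\rho:\Omega\to B$. Modulo $p$, it sends $v_1=u_1v$ to $y_1$.

Given $\gamma$ as in the statement, let $\bar\gamma\in\THH^{2p}(\Lambda_r;B)$ be the composite
\[\Lambda_r\longrightarrow\Lambda\stackrel{\gamma}{\longrightarrow}\Sigma^{2p}\Omega\stackrel{\rho}{\longrightarrow}\Sigma^{2p}B.\]
Then $c(\bar\gamma)\in\mathbb{F}_p^\times\cdot y_1$. The map $\gamma_{\widetilde M}$ is $\gamma\otimes_{\Lambda_r}M$, so $\bar\gamma_M$ factors through it.

Suppose that $\gamma_{\widetilde M}=0$. Then $\bar\gamma_M=0$. By naturality of $\sigma^*$ for the map of $B$-bimodules $B\to\Hom_S(M,M)$, we get $(\sigma^*\bar\gamma)_M=0$ in $\Ext_R^{2p}(M,M)$. But $c(\sigma^*\bar\gamma)=c(\bar\gamma)$, so this contradicts Corollary \ref{detect finite}.
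\end{proof}

\section{Algebraicity fails when $2p<n^2+n$.}\label{main section}

\begin{theorem}\label{main 1}
If $n^2+n>2p$, then there is an $E(n)_*E(n)$-comodule of finite length which is not isomorphic to $E(n)_*X$ for any spectrum $X$. Consequently, for $(n,p)\neq (1,2),(2,3)$, every $E(n)_*E(n)$-comodule is realizable if and only if $n^2+n<2p$.
\end{theorem}
\begin{proof}
Suppose that $n^2+n>2p$, and let $o$ be the obstruction class of $L=\End(\hat E)$. By Lemma \ref{coefficient}, $c(o)=\epsilon v_1$. So $o_{\widetilde M}\neq 0$, by Theorem \ref{detection}. By Lemma \ref{realizable}, $\widetilde M$ is not realizable over $L$. The comodule attached to $\widetilde M$ by Lemma \ref{comodules} is then not realizable.

The equation $n^2+n=2p$ forces $(n,p)=(2,3)$. So it remains to treat the case $n^2+n<2p$ with $(n,p)\neq(1,2)$. This case is known, and we recall the argument. We have $p>n+1$, so the category of comodules has injective dimension $n^2+n$. The obstructions to realizing a comodule $C$ lie in the groups $\Ext^{s+2,s}(C,C)$ for $s\geq 1$; see \cite{Franke,Pst,PP} for both facts. Every comodule is a direct sum of comodules concentrated in one residue class of degrees modulo $q$. For such a comodule, the obstruction groups vanish unless $q$ divides $s$. In that case $s+2\geq 2p>n^2+n$, so they vanish as well.
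\end{proof}

\begin{theorem}\label{main 2}
If $n^2+n>2p$, then neither the $E(n)$-local nor the $K(n)$-local stable homotopy category is an algebraic triangulated category.
\end{theorem}
\begin{proof}
Both are full triangulated subcategories of the stable homotopy category which contain $\hat E$. We show that no such subcategory $\mathcal{T}$ is algebraic.

Suppose that $\mathcal{T}$ is equivalent to the homotopy category of a pretriangulated differential graded category. Let $\hat E'$ be the object corresponding to $\hat E$, and let $L'$ be its differential graded endomorphism ring. The functors represented by $\hat E$ and by $\hat E'$ identify the opposite of the triangulated subcategory generated by $\hat E$ with $\langle L\rangle$ and with $\langle L'\rangle$, respectively. So there is a triangulated equivalence $\langle L\rangle\simeq\langle L'\rangle$ sending $L$ to $L'$. In particular $\pi_*L'\cong\pi_*L$, and $L'$ is sparse.

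Let $o,o'\in\THH^{2p}(\Lambda;\Omega)$ be the two obstruction classes. By Lemma \ref{coefficient}, $c(o)=\epsilon v_1$ and $c(o')=0$. So Theorem \ref{detection} applies to $o-o'$, and shows that $o_{\widetilde M}\neq o'_{\widetilde M}$. This contradicts Lemma \ref{invariance}.
\end{proof}

\begin{corollary}\label{franke cor}
Let $p\geq 5$. An equivalence between the $E(n)$-local stable homotopy category and the derived category of differential $E(n)_*E(n)$-comodules, compatible with the homology functors, exists if $p>\frac{n^2+n+2}{2}$ and does not exist if $p<\frac{n^2+n+2}{2}$.
\end{corollary}
\begin{proof}
Existence is the theorem of \cite{PP}. If $p<\frac{n^2+n+2}{2}$, then $2p\leq n^2+n$, and equality is impossible for $p\geq 5$. Every comodule is the homology of a differential comodule, namely itself with the zero differential. So an equivalence would contradict Theorem \ref{main 1}.
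\end{proof}

\begin{remark}
The module $\widetilde M$ is not given explicitly. It comes from a localization sequence in $K$-theory, and we have no bound on its length. In particular, we make no claim about specific comodules such as $E(n)_*/(p,v_1,\dots,v_{n-1})$, or about differentials in \eqref{adams} when $X$ is the sphere.

Theorem \ref{main 1} does not decide realizability for $(n,p)=(1,2)$ or $(2,3)$, and Corollary \ref{franke cor} does not treat $p=\frac{n^2+n+2}{2}$.
\end{remark}

\section{Explicit ranges at low heights.}

The first case of our theorems with $p>n+1$ is $n=3$, $p=5$. There the stabilizer group has no $p$-torsion, the category of comodules has injective dimension $12$, and some comodule has a nonzero obstruction in $\Ext^{10,8}$.

The table records the situation for $3\leq n\leq 7$. In the second column, some comodule is not realizable, and there is no algebraic model of any kind. In the last column, Franke's equivalence holds by \cite{PP}. In the last two columns, every comodule is realizable.
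\[
\begin{array}{c|c|c|c}
n & \text{not algebraic} & p=\frac{n^2+n+2}{2} & \text{Franke's equivalence holds}\\ \hline
3 & p\leq 5 & p=7 & p\geq 11\\
4 & p\leq 7 & p=11 & p\geq 13\\
5 & p\leq 13 & \text{none} & p\geq 17\\
6 & p\leq 19 & \text{none} & p\geq 23\\
7 & p\leq 23 & p=29 & p\geq 31
\end{array}
\]

\end{document}
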